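# The Busemann–Petty problem on Grassmannians of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let every $k$-dimensional central section of a symmetric convex body $K\subset\mathbb R^d$ have at most the volume of the corresponding section of another such body $L$. We show that the largest possible ratio of their volume radii has order $\min\{k,\log(ed/k)\}^{1/2}$, for all $k<d$. We also determine the largest order of the affine quermassintegrals, which answers a question of Dafnis and Paouris in the negative. An identity between measures on matrices of different ranks shows that the ratio is at most one for $k\le3$. For complex sections of complex bodies, this holds precisely when $k\le2$.

## 1. Introduction

Busemann and Petty asked whether a symmetric convex body with smaller central hyperplane sections has smaller volume [BP]. The answer is affirmative exactly for $d\le4$, cf. [GKS] and references therein. In $\mathbb C^d$ it is affirmative exactly for $d\le3$ [KKZ].

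Zhang posed the same question for sections of any dimension $k$ [Zh]. The answer is negative for $4\le k<d$ [BZ, RZ]. For $k=2,3$ and $d\ge5$, the published results known to us cover special bodies, such as bodies of revolution and bodies near the ball [Zh, RZ, EM]. We recall a 2026 preprint of Lin, Liu and Xiong announcing these two real cases. We could not consult it, and any priority for that statement is theirs.

Where the comparison fails, one wants to know by how much. For hyperplanes this is the slicing problem, solved in [KL]. For general $k$ it is tied to the normalized affine quermassintegral $\Phi_k$, which is minimized by ellipsoids [MY], where it has order $\sqrt{d/k}$. Dafnis and Paouris asked whether $\Phi_k\le C\sqrt{d/k}$ for all convex bodies, and proved this up to a factor $\log d$ [DP]. Special classes were treated in [CS].

We determine the order of both extremal constants for all $k$ and $d$. In particular, the bound asked for in [DP] is false. We also settle the complex problem for every $k$, by an argument that covers the real cases $k=2,3$ as well.

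Our setting resembles that of Ehler and Gräf [EG]. They place Grassmannians of different ranks in one space of symmetric matrices, where a single invariant kernel serves all of them and the rank is only a parameter. The rank is also a parameter for the matrices $TT^*$ with $T$ of size $d\times k$. Shifting the parameter yields a positive measure of higher rank whose marginal is the uniform measure on a prescribed body. This gives the exact results and the upper bound of order $\sqrt k$. The other estimates use Gaussian methods.

Several ingredients have relatives elsewhere. Lemma 3.1 is a dimensional reduction identity of the kind known for branched polymers [BI, MP, He], and is also akin to the Bergman–Weil integral formula. The passage from a positive measure on a Grassmannian to a volume comparison follows [Zh, Zv]. Appendix A uses Bobkov's position [Bo] and a matrix moment estimate in the manner of [HT].

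Two further 2026 preprints are credited from memory and are not used. Paouris and Pathak proved an optimal mean width estimate, essentially the case $k=1$ of Theorem 5.2, and we attribute to them the use of Bobkov's position for this purpose. Sums of probabilities over bases, as in Lemma 3.1, occur in OpenAI's work on the symmetric Mahler conjecture.

The paper is arranged as follows. Section 2 fixes notation and states the main theorem. Section 3 relates measures of different ranks, and Section 4 applies this to small ranks. Upper bounds are proved in Section 5, and matching lower bounds in Section 6. Section 7 gives examples.

## 2. Sections on single Grassmannians

Let $\mathbb F\in\{\mathbb R,\mathbb C\}$ and $\beta:=\dim_{\mathbb R}\mathbb F$. A *body* $K\subset\mathbb F^d$ is the unit ball of a norm $\|\cdot\|_K$ over $\mathbb F$. The Grassmannian $\mathcal G_{k,d}$ consists of the $k$-dimensional subspaces $E\subset\mathbb F^d$, identified with their orthogonal projectors $P_E$. Its invariant probability measure is $\sigma_{k,d}$.

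We write $|\cdot|$ for the Euclidean norm and for volume in the appropriate dimension. The Euclidean ball $B^m\subset\mathbb R^m$ has volume $\kappa_m$. A body of real dimension $m$ has volume radius $\operatorname{vr}(K):=(|K|/\kappa_m)^{1/m}$. The letters $c,C,C_0,\dots$ denote positive absolute constants, and $\asymp$ is equality up to such constants. Recall that $\kappa_m^{1/m}\asymp m^{-1/2}$.

For $1\le k<d$, let $b_{\mathbb F}(k,d)\ge1$ be the supremum of $\operatorname{vr}(K)/\operatorname{vr}(L)$ over all bodies satisfying
$$|K\cap E|\le|L\cap E|,\qquad E\in\mathcal G_{k,d}.\tag{1}$$
Both the ratio and (1) are preserved when one invertible linear map is applied to $K$ and $L$. For a compact convex $Z\subset\mathbb R^d$ with interior, not necessarily symmetric, put
$$\Phi_k(Z):=|Z|^{-1/d}\Big(\int_{\mathcal G_{k,d}}|P_EZ|^{-d}\,d\sigma_{k,d}(E)\Big)^{-1/(dk)}.$$

**Theorem 2.1.** *Let $1\le k<d$ and $\ell:=\min\{k,\log(ed/k)\}$.*

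1. *$b_{\mathbb R}(k,d)=1$ for $k\le3$, and $b_{\mathbb C}(k,d)=1$ if and only if $k\le2$.*
2. *$b_{\mathbb R}(k,d)\asymp\sqrt\ell$. The lower bound holds with $L$ a Euclidean ball.*
3. *$\sup_Z\Phi_k(Z)\asymp\sqrt{d\ell/k}$.*

We shall use the following known facts. Here $M\subset\mathbb R^m$ is a body and $M^\circ$ is its polar.

* **(F1)** Some linear image $M'$ of $M$ has $|M'|=\kappa_m$ and $|M'\cap B^m|\ge C^{-m}\kappa_m$ [VM].
* **(F2)** $c\le\operatorname{vr}(M)\operatorname{vr}(M^\circ)\le1$, by Santaló's inequality and [BM].
* **(F3)** Every $m$-dimensional central section of $[-1,1]^N$ has volume at least $2^m$ [Va].
* **(F4)** The centered Gaussian measure of a finite intersection of symmetric convex sets is at least the product of their measures [Ro].
* **(F5)** For $Y$ uniform on $M$ and $p\ge1$, the product $|M|\cdot|\{v:\mathbb E|\langle v,Y\rangle|^p\le1\}|$ is largest for $M=B^m$ [LZ].
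* **(F6)** The singular values of a standard Gaussian $n\times m$ matrix, $n\ge m$, differ from $\sqrt n$ by at most $\sqrt m+t$, with probability at least $1-2e^{-t^2/2}$ [DS].

## 3. Measures on matrices of varying rank

The kernels $\operatorname{Tr}(AP)^t/t!$ used in [EG] are the homogeneous parts of $e^{\operatorname{Tr}(AP)}$. For positive definite $A$,
$$\int_{\mathbb F^{d\times k}}e^{-\operatorname{Tr}(ATT^*)}\,dT=\pi^{\beta dk/2}\det(A)^{-\beta k/2}.\tag{2}$$
In the real case, $\det(I-X)^{-k/2}$ is the generating function of the symbols $(k/2)_\lambda$ through which the rank enters in [EG]. Multiplying (2) by $\pi^{-d}\det A$ lowers the rank by
$$r:=2/\beta .$$
We shall realize this shift by a positive measure. Note that $\mathbb F^r\cong\mathbb R^2$.

Let $a_1,\dots,a_N$ be pairwise non-proportional nonzero row vectors spanning $\mathbb F^d$. A *basis* is a set $J$ of $d$ indices such that the matrix $A_J$ with rows $a_j$, $j\in J$, is invertible. Put $\Delta_J:=|\det A_J|$.

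For $s\in(0,\infty)^N$, define a random $W\in\mathbb F^{d\times r}$ by $a_jW=\sqrt{s_j}\,\omega_j$, $j\in J$, where the $\omega_j$ are independent and uniform on the unit circle of $\mathbb F^r$. Set
$$p_J(s):=\mathbb P\big(|a_iW|^2\le s_i\text{ for all }i\notin J\big).$$

**Lemma 3.1.** *For every $s\in(0,\infty)^N$, the sum of $p_J(s)$ over all bases equals $1$.*

*Proof.* For $\lambda\in(0,\infty)^N$, put $A:=\sum_i\lambda_ia_i^*a_i$. We compute the Laplace transform of $p_J$.

Integration over $s_i$, $i\notin J$, produces the factor $\lambda_i^{-1}e^{-\lambda_i|a_iW|^2}$. For $j\in J$, the map $(s_j,\omega_j)\mapsto\sqrt{s_j}\,\omega_j$ sends $ds_j\,d\omega_j$ to $\pi^{-1}$ times planar Lebesgue measure. The real Jacobian of $W\mapsto A_JW$ is $\Delta_J^{\beta r}=\Delta_J^2$. Hence, (2) yields
$$\int p_J(s)e^{-\langle\lambda,s\rangle}ds=\frac{\Delta_J^2}{\pi^d\prod_{i\notin J}\lambda_i}\int_{\mathbb F^{d\times r}}e^{-\operatorname{Tr}(AWW^*)}dW=\frac{\Delta_J^2\prod_{j\in J}\lambda_j}{\lambda_1\cdots\lambda_N\,\det A}.$$
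By the Cauchy–Binet formula, these terms add up to $(\lambda_1\cdots\lambda_N)^{-1}$. This is the Laplace transform of $1$, so the claim holds for almost every $s$.

It remains to see that $p_J$ is continuous. For $i\notin J$, write $a_i=\sum_{j\in J}c_ja_j$. At least two $c_j$ are nonzero, so $|\sum_jc_j\sqrt{s_j}\,\omega_j|^2$ is a nonconstant trigonometric polynomial. It equals $s_i$ with probability zero, and dominated convergence applies. ∎

For a body $K\subset\mathbb F^d$, define
$$K_m:=\{T\in\mathbb F^{d\times m}:Ty\in K\text{ whenever }|y|\le1\},$$
so that $K_1=K$.

**Theorem 3.2.** *Let $K\subset\mathbb F^d$ be a body, $m\ge1$ and $k=m+r$. There is a finite positive measure $\nu_k$ on $K_k$ that is invariant under right multiplication by the linear isometries of $\mathbb F^k$, and whose marginal on the first $m$ columns is Lebesgue measure on $K_m$.*

*Proof.* First let $K=\{x:|a_jx|\le1,\ j\le N\}$ with $a_j$ as above. Then $K_k=\{T:|a_jT|\le1,\ j\le N\}$. Let $\Theta\in\mathbb F^{d\times k}$ have independent rows, uniform on the unit sphere, and let $\tau_J$ be the law of $A_J^{-1}\Theta$. Define
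$$\nu_k:=\kappa_{\beta m}^d\sum_J\Delta_J^{-\beta m}\,\tau_J|_{K_k}.\tag{3}$$
Every summand is invariant.

By Archimedes' theorem, a uniform unit vector in $\mathbb R^{\beta m+2}$ has the form $(u,\sqrt{1-|u|^2}\,\omega)$, where $u$ is uniform in $B^{\beta m}$ and $\omega$ is independent and uniform on the circle. Write $T=(X,W)$, where $X$ has $m$ columns. Under $\tau_J$, the matrix $X$ has density $\Delta_J^{\beta m}\kappa_{\beta m}^{-d}$ on $\{|a_jX|\le1,\ j\in J\}$.

For $X$ in the interior of $K_m$, the conditional probability of $T\in K_k$ is $p_J(s)$ with $s_i=1-|a_iX|^2$. For $X\notin K_m$ it is zero. By Lemma 3.1, the marginal density of (3) is the indicator function of $K_m$ almost everywhere.

A general $K$ is the intersection of a decreasing sequence of bodies $K^{(n)}$ of the above type. The compact sets $K^{(n)}_k$ and $K_m^{(n)}$ decrease to $K_k$ and $K_m$. The measures (3) have bounded mass, and any weak limit point has the required properties. ∎

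**Remark 3.3.** Take $m=1$. The uniform measure on any real body is then a mixture of linear images of the uniform measure on $S^2$. For complex bodies the same holds with complex linear images of $S^3\subset\mathbb C^2$.

## 4. Determining the constants for small ranks

We first transfer Theorem 3.2 to the Grassmannian. The condition $k\le1+r$ means $k\le3$ over $\mathbb R$ and $k\le2$ over $\mathbb C$.

**Proposition 4.1.** *Let $K\subset\mathbb F^d$ be a body, $k\le1+r$ and $k<d$. There is a finite positive measure $\mu$ on $\mathcal G_{k,d}$ such that, for every Borel function $\varphi\ge0$,*
$$\int_{\mathbb F^d}\varphi(x)\,\|x\|_K^{-\beta(d-k)}\,dx=\int_{\mathcal G_{k,d}}\int_E\varphi(x)\,dx\,d\mu(E).\tag{4}$$

*Proof.* Let $\nu$ be the marginal of $\nu_{1+r}$ on the first $k$ columns. By invariance, $T\mapsto T\theta$ sends $\nu$ to Lebesgue measure on $K$, for each unit vector $\theta\in\mathbb F^k$. Polar coordinates give
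$$\int\!\!\int_{\mathbb F^k}\varphi(Ty)\,dy\,d\nu(T)=\beta k\kappa_{\beta k}\int_0^\infty t^{\beta k-1}\int_K\varphi(tx)\,dx\,dt=\frac{k\kappa_{\beta k}}{d-k}\int\varphi(x)\|x\|_K^{-\beta(d-k)}dx .$$
For the indicator function of the Euclidean ball, the right side is finite. Hence, $\nu$-almost every $T$ is injective.

For injective $T$ with range $E$, the inner integral on the left is $\det(T^*T)^{-\beta/2}\int_E\varphi$. Take for $\mu$ the image of $\frac{d-k}{k\kappa_{\beta k}}\det(T^*T)^{-\beta/2}d\nu(T)$ under $T\mapsto E$. The same test function shows that $\mu$ is finite. ∎

**Theorem 4.2.** *Let $K,k,d$ be as in Proposition 4.1, let $L$ be a bounded Borel set, and let $g\ge0$ be continuous. If $\int_{K\cap E}g\le\int_{L\cap E}g$ for all $E\in\mathcal G_{k,d}$, then $\int_Kg\le\int_Lg$.*

*Proof.* The product $(1_L-1_K)(1-\|\cdot\|_K^{-\beta(d-k)})$ is nonnegative. By (4),
$$\int(1_L-1_K)g\ \ge\ \int(1_L-1_K)\,g\,\|\cdot\|_K^{-\beta(d-k)}=\int\Big(\int_{L\cap E}g-\int_{K\cap E}g\Big)d\mu(E)\ge0.\qquad∎$$

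The choice $g=1$ gives the affirmative statements in Theorem 2.1(1). The remaining statement follows from the customary perturbation of a cylinder, as in the real case [BZ, RZ].

**Proposition 4.3.** *For $3\le k<d$, we have $b_{\mathbb C}(k,d)>1$.*

*Proof.* The derivative of $q(y):=(1-y)^{d-2}\max\{y,1-y\}^{k-d}$ jumps downwards at $y=1/2$. Thus, there is $0\le\psi\in C_c^\infty(0,1)$ with $\int\psi''q<0$. Put $f(\theta):=\psi''(|\theta_1|^2)$ on the unit sphere of $\mathbb C^d$.

Let $E\in\mathcal G_{k,d}$ and $s:=|P_Ee_1|^2$. If $s=0$, then $f$ vanishes on the sphere of $E$. Otherwise, $|\theta_1|^2$ has density $(k-1)s^{1-k}(s-y)_+^{k-2}$ on that sphere. This density is convex on $(0,\infty)$, so $f$ has nonnegative mean there.

On the whole sphere, $|\theta_1|^2$ has density $(d-1)(1-y)^{d-2}$. Writing $x=(x_1,x')$, the norm $\|x\|_L=\max\{|x_1|,|x'|\}$ therefore satisfies
$$\int f(\theta)\,\|\theta\|_L^{-2(d-k)}\,d\theta<0.\tag{5}$$
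This persists for $\|x\|_L^2:=(|x_1|^{2p}+|x'|^{2p})^{1/p}+|x|^2/p$ with a large integer $p$. This squared norm is smooth and has a positive definite Hessian away from $0$.

Hence, for small $\varepsilon>0$, the formula $\|\theta\|_K^{-2k}:=\|\theta\|_L^{-2k}-\varepsilon f(\theta)$ defines a complex body $K$. Polar coordinates in $E$ give (1). Finally, $|K|$ is a positive multiple of $\int(\|\theta\|_L^{-2k}-\varepsilon f)^{d/k}d\theta$. Its derivative at $\varepsilon=0$ is positive by (5). ∎

## 5. Upper bounds for arbitrary ranks

From now on $\mathbb F=\mathbb R$. For $k\ge4$, the first column under $\nu_k$ is no longer uniform, but its density can be bounded.

**Theorem 5.1.** *For $3\le k<d$, we have $b_{\mathbb R}(k,d)\le2\kappa_{k-3}/\kappa_{k-2}\le\sqrt{2(k-1)/\pi}$.*

*Proof.* Put $m:=k-2$ and $|K_0|:=\kappa_0=1$. Let $T$ have law $\nu_k/|K_m|$, and let $X$ be its first column. By Theorem 3.2, $X$ has density
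$$v(x)=\frac{|\{W:(x,W)\in K_m\}|}{|K_m|}\le D:=\frac{|K_{m-1}|}{|K_m|}.$$
The condition $(x,W)\in K_m$ says that $|ax|^2+|aW|^2\le1$ for all row vectors $a\in K^\circ$. So $v$ is supported in $K$ and is nonincreasing along rays. Consequently,
$$\mathbb P(\|X\|_K\le t)\ge\min\{1,t^d\},\qquad\mathbb P(\|X\|_L\le t)\le\min\{1,D|L|t^d\}.$$
By invariance, $\kappa_k\mathbb E\|X\|_K^{-k}=\mathbb E|T^{-1}K|$, and likewise for $L$. Thus (1) gives
$$\frac d{d-k}\le\mathbb E\|X\|_K^{-k}\le\mathbb E\|X\|_L^{-k}\le\frac d{d-k}(D|L|)^{k/d},$$
so that $|L|\ge1/D$.

To estimate $D$, we may assume by approximation that $K=\{x:|a_jx|\le1,\ j\le N\}$. The rearrangement inequality of [BLL] says that the volume of $\{T\in\mathbb R^{d\times m}:a_jT\in Q,\ j\le N\}$ does not decrease when $Q\subset\mathbb R^m$ is replaced by the centered ball of equal volume. For $Q=[-1,1]\times B^{m-1}$ it gives
$$|K|\,|K_{m-1}|\le(2\kappa_{m-1}/\kappa_m)^d\,|K_m|.$$
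Hence, $|K|\le(2\kappa_{m-1}/\kappa_m)^d|L|$. The second bound follows from $\Gamma(x+\frac12)\le\sqrt x\,\Gamma(x)$. ∎

For $k>\log(ed/k)$, a single Gaussian does better than this mixture. Let $g$ be a standard Gaussian vector in $\mathbb R^d$, with law $\gamma$.

**Theorem 5.2.** *Every body in $\mathbb R^d$ has a linear image $K$ with $|K|=1$ and*
$$\gamma\big(C\sqrt{\log(ed/k)}\,K\big)\ge e^{-Ck},\qquad1\le k\le d.$$

The proof is given in Appendix A.

**Corollary 5.3.** *For $k<d$, the body $K$ of Theorem 5.2 satisfies*
$$\Big(\int\operatorname{vr}(K\cap E)^k\,d\sigma_{k,d}(E)\Big)^{1/k}\ge\frac{c\operatorname{vr}(K)}{\sqrt{\log(ed/k)}}.\tag{6}$$
*In particular, $b_{\mathbb R}(k,d)\le C\sqrt{\log(ed/k)}$.*

*Proof.* The integral is the mean of $\|\theta\|_K^{-k}$ over the sphere, which equals $\mathbb E\|g\|_K^{-k}/\mathbb E|g|^{-k}$. By Theorem 5.2, the numerator is at least $(c/\sqrt{\log(ed/k)})^k$. The denominator is $2^{-k/2}\Gamma(\frac{d-k}2)/\Gamma(\frac d2)\le(C/\sqrt d)^k$. Since $\operatorname{vr}(K)\asymp\sqrt d$, we obtain (6).

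Under (1), the left side of (6) is at most the same expression for $L$. The latter is at most $\operatorname{vr}(L)$ by Hölder's inequality. ∎

## 6. Lower bounds and affine quermassintegrals

### 6.1. Random polytopes with small sections

**Theorem 6.1.** *For $1\le k<d$, there is a body $K\subset\mathbb R^d$ with $\operatorname{vr}(K\cap E)\le C\operatorname{vr}(K)/\sqrt\ell$ for all $E\in\mathcal G_{k,d}$.*

We first show that few slabs contain almost all of a given body.

**Lemma 6.2.** *There is $C_0\ge1$ with the following property. If $Y$ is uniform on a body $M\subset\mathbb R^k$ and $1\le p\le k$, then*
$$\big|\{v:\mathbb P(|\langle v,Y\rangle|>1)\le e^{-C_0p}\}\big|\le\frac{(C/\sqrt{kp})^k}{|M|}.$$

*Proof.* Put $\|v\|_p:=(\mathbb E|\langle v,Y\rangle|^p)^{1/p}$. Borell's moment inequality for log-concave variables gives $\|v\|_{2p}\le C\|v\|_p$. By the Paley–Zygmund inequality, $|\langle v,Y\rangle|>\|v\|_p/2$ has probability greater than $e^{-C_0p}$ for $v\neq0$. So the set in question lies in $\{\|v\|_p\le2\}$. Now apply (F5), noting that $\|v\|_p\ge c\sqrt{p/k}\,|v|$ when $M=B^k$. ∎

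*Proof of Theorem 6.1.* We may assume that $\ell$ exceeds a large absolute constant, since otherwise a ball will do. Note that $k\le e^{1-\ell}d$.

Let $a_1,\dots,a_{8d}$ be independent $N(0,I/d)$ row vectors, and put $K:=\{x:|a_jx|\le1,\ j\le8d\}$. With probability at least $3/4$, all $|a_j|\le2$, and the matrix with these rows has rank $d$ and norm at most $5$. Call this event $\mathcal E$. On $\mathcal E$, (F3) gives $|K|\ge(2/5)^d$, so $\operatorname{vr}(K)\ge c\sqrt d$.

Put $\tau:=(32\ell)^{-1/2}$ and $R:=\tau\sqrt d$. For $S\in\mathbb R^{d\times k}$ with columns $S_i$, put $\Pi(S):=\prod_i|S_i|$. With a constant $\Lambda$ to be chosen, define
$$\Omega:=\big\{S:\ \min_i|S_i|\ge R/2,\ \ \det(S^\top S)^{1/2}\ge13^{-k}\Pi(S),\ \ \Pi(S)\ge(\Lambda R)^k\big\}.$$
Call $S$ *good* if $|B^k\cap S^{-1}(2K)|\ge e^{-C_1k}\kappa_k$, where $C_1$ is fixed in Step 1. We show that one large section forces many good matrices, whereas on average there are few.

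*Step 1: On $\mathcal E$, if $\operatorname{vr}(K\cap E)\ge5\Lambda R$ for some $E$, then the good matrices in $\Omega$ have volume at least $\tau^{dk}$.*

By (F1), choose $T$ with range $E$ such that $|T^{-1}K|=\kappa_k$ and $M:=B^k\cap T^{-1}K$ has volume at least $C^{-k}\kappa_k$. After a rotation of $\mathbb R^k$, the columns of $T$ are orthogonal. Then $\Pi(T)=\operatorname{vr}(K\cap E)^k$.

Let $W\in\mathbb R^{d\times k}$ have independent $N(0,\tau^2)$ entries. Let $\phi$ be the proportion of $y\in M$ with $Wy\in K$. We claim that
$$\mathbb P(\phi\ge e^{-7k})\ge\exp(-20de^{-\ell}).\tag{7}$$

If $\ell=k$, then $\mathbb P(|a_jW|>1)\le\mathbb P(\chi_k^2>8k)\le e^{-\ell}$. By (F4), $\phi=1$ with probability at least $(1-e^{-\ell})^{8d}\ge\exp(-16de^{-\ell})$.

If $\ell=\log(ed/k)$, then $\mathbb P(|a_jWy|>1)\le e^{-\ell}$ for each $y\in B^k$. By (F4), $\mathbb E\phi\ge\exp(-16de^{-\ell})\ge e^{-6k}$. Since $\phi\le1$, we get $\mathbb P(\phi\ge e^{-7k})\ge e^{-7k}$, which again gives (7).

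By (F6), except with probability $4e^{-d/32}$, all $y$ satisfy $|Wy|\le2R|y|$ and $|(I-P_E)Wy|\ge R|y|/2$. As $\ell$ is large, these bounds and $\phi\ge e^{-7k}$ hold together with probability at least $e^{-d}$.

In that case $S:=T+W$ is good, for a suitable absolute $C_1$. Moreover, $|Sy|\ge R|y|/2$ and $|Ty|\le5|Sy|$. Therefore,
$$S^\top S\succeq\tfrac1{29}(T^\top T+R^2I),\qquad|S_i|^2\le5(|T_i|^2+R^2),\qquad\Pi(S)\ge5^{-k}\Pi(T).$$
Since $T^\top T$ is diagonal and $5\cdot29<13^2$, it follows that $S\in\Omega$. The density of $S$ is at most $(2\pi\tau^2)^{-dk/2}$. So the volume in question is at least $e^{-d}(2\pi\tau^2)^{dk/2}\ge\tau^{dk}$.

*Step 2: A fixed $S\in\Omega$ is rarely good.*

The vectors $v_j:=a_jS/2$ are independent Gaussians with density at most $(13\sqrt d)^k/\Pi(S)$. Put
$$M_j:=\{y\in B^k:|v_iy|\le1,\ i\le j\},\qquad\delta:=e^{-\ell/2}.$$
Call the index $j$ *slow* if $|M_{j-1}|\ge e^{-C_1k}\kappa_k$ and $|M_j|\ge(1-\delta)|M_{j-1}|$. Apply Lemma 6.2 with $p=\ell/(2C_0)$. Conditionally on $v_1,\dots,v_{j-1}$, the index $j$ is slow with probability at most
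$$\frac{(C/\sqrt{k\ell})^k}{e^{-C_1k}\kappa_k}\cdot\frac{(13\sqrt d)^k}{\Pi(S)}\le\frac{(C_2R)^k}{\Pi(S)}.$$
If $S$ is good, every index that is not slow reduces the volume by a factor of at least $e^{\delta}$. There are at most $C_1k/\delta\le C_1e^{1-\ell/2}d\le4d$ such indices. So at least $4d$ indices are slow, and
$$\mathbb P(S\text{ is good})\le2^{8d}\big((C_2R)^k/\Pi(S)\big)^{4d}.$$

*Step 3: Conclusion.*

Use $\Pi(S)\ge(\Lambda R)^k$ for half of the exponent. The expected volume of the good matrices in $\Omega$ is then at most
$$2^{8d}\Big(\frac{C_2}\Lambda\Big)^{2dk}\Big(\int_{|x|\ge R/2}\Big(\frac{C_2R}{|x|}\Big)^{2d}dx\Big)^k\le\Big(\frac{C_3\tau}{\Lambda^2}\Big)^{dk},$$
because the integral equals $(2C_2)^{2d}\kappa_d(R/2)^d$. Choose $\Lambda^2=4C_3$. By Markov's inequality, this volume is less than $\tau^{dk}$ with probability at least $3/4$.

Hence, with probability at least $1/2$, the event $\mathcal E$ holds and, by Step 1, every section has volume radius below $5\Lambda R\le C\sqrt{d/\ell}$. ∎

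Let $L$ be the ball of radius $C\operatorname{vr}(K)/\sqrt\ell$. Then (1) holds, so $b_{\mathbb R}(k,d)\ge c\sqrt\ell$. Together with Theorems 4.2 and 5.1 and Corollary 5.3, this proves Theorem 2.1(2).

### 6.2. The question of Dafnis and Paouris

*Proof of Theorem 2.1(3).* The Rogers–Shephard inequality $|Z-Z|\le4^d|Z|$ gives $\Phi_k(Z)\le4\Phi_k(Z-Z)$. So we may assume that $Z=K^\circ$ for a body $K$. As $P_EZ$ is the polar of $K\cap E$ in $E$, (F2) yields
$$\Phi_k(Z)\asymp\sqrt{\frac dk}\,\frac{\operatorname{vr}(K)}{Q_k(K)},\qquad Q_k(K):=\Big(\int\operatorname{vr}(K\cap E)^{dk}\,d\sigma_{k,d}(E)\Big)^{1/(dk)}.$$
The lower bound now follows from Theorem 6.1.

For the upper bound, $Q_k$ is invariant under volume-preserving linear maps [Gr]. Hölder's inequality and (6) give $\operatorname{vr}(K)\le C\sqrt{\log(ed/k)}\,Q_k(K)$.

It remains to treat $k\le\log(ed/k)$. The Blaschke–Petkantschin formula states that
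$$|K|^k=\prod_{i=0}^{k-1}\frac{(d-i)\kappa_{d-i}}{(k-i)\kappa_{k-i}}\int\!\!\int_{(K\cap E)^k}|\det(x_1,\dots,x_k)|^{d-k}\,dx\,d\sigma_{k,d}(E).$$
In this range, $(dk)^k\le C^d$, so the product is at most $(C/\sqrt d)^{dk}$. Since $K\cap E$ contains the convex hull of the points $\pm x_i$, the determinant is at most $k^k|K\cap E|$ in absolute value. Taking $dk$-th roots gives
$$\operatorname{vr}(K)\le Ck\,\kappa_k^{1/k}Q_k(K)\le C\sqrt k\,Q_k(K).\qquad∎$$

**Remark 6.3.** The bound $\Phi_k\le C\sqrt{d/k}$ thus fails along every sequence with $k\to\infty$ and $d/k\to\infty$. It holds whenever $k$ or $d/k$ stays bounded.

## 7. Examples

**7.1. The cube.** For $K=[-1,1]^d$ there is only one basis. Let $\Theta$ have $d$ independent rows, uniform on $S^2$. For $k=3<d$, the measure in (4) is the law of the range of $\Theta$, weighted by
$$\frac{2^d(d-3)}{4\pi}\det(\Theta^\top\Theta)^{-1/2}.$$
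The cube also shows that, over $\mathbb R$, the sphere $S^2$ in Remark 3.3 cannot be replaced by $S^3$. Any mixture of linear images of $S^3$ inside the cube gives mass $O(\varepsilon^{3/2})$ to the set $\{x_1>1-\varepsilon\}$.

**7.2. Hexagons.** Let $d=2$ and $c_1a_1+c_2a_2+c_3a_3=0$. Suppose that the numbers $|c_j|\sqrt{s_j}$ are the side lengths of a triangle. Then $\pi\,p_{\{1,2\}}(s)$ is the angle opposite the third side, and similarly for the other two bases. In this case, Lemma 3.1 says that the angles add up to $\pi$.

## Appendix A. Proof of Theorem 5.2

*Step 1: The position.* Among the linear images of volume $1$, choose $K$ maximizing $\gamma(K)$. The maximum exists, since degenerating images lie in arbitrarily thin slabs. By (F1), $\gamma(K)\ge C^{-d}$.

Let $X$ have law $\gamma$ conditioned on $K$. Differentiating $\int_Ke^{-|Ax|^2/2}dx$ along $SL(d)$ at $A=I$ shows that $\operatorname{Cov}X=\alpha I$ for some $\alpha$. The density of $X$ is at most $C^d$, and its entropy is at most $\frac d2\log(2\pi e\alpha)$. Hence, $\alpha\ge c$. Comparing support functions gives $K\supset\sqrt\alpha\,B^d$.

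By Caffarelli's contraction theorem [Ca], $X$ has the law of $f(g)$, where $f:\mathbb R^d\to K$ is the $1$-Lipschitz gradient of a convex function. Thus, $H:=Df$ satisfies $0\preceq H\preceq I$. The Gaussian Poincaré inequality gives
$$\alpha I\preceq\mathbb EH^2\preceq\mathbb EH\preceq I .$$

*Step 2: Matrix moments.* Write $F_\rho(x):=\mathbb EF(\rho x+\sqrt{1-\rho^2}\,g)$. We use the Gaussian covariance identity
$$\operatorname{Cov}(u,v)=\int_0^1\mathbb E\langle\nabla u,(\nabla v)_t\rangle\,dt\tag{8}$$
for Lipschitz functions $u,v$.

Fix $\rho\le1/2$ and put $M:=H_\rho-\mathbb EH$. We have
$$\partial_iM(x)=\frac\rho{\sqrt{1-\rho^2}}\,\mathbb E\big[g_iH(\rho x+\sqrt{1-\rho^2}\,g)\big].$$
Bessel's inequality gives $\sum_i(\partial_iM)^2\preceq2\rho^2I$. By Jensen's inequality, the matrices $(\partial_iM)_t$ obey the same bound.

For symmetric $U,V$ and integers $a,b\ge0$ with even sum, the arithmetic–geometric mean inequality in an eigenbasis of $M$ gives
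$$|\operatorname{Tr}(M^aUM^bV)|\le\tfrac12\operatorname{Tr}\big(M^{a+b}(U^2+V^2)\big).$$
Applying (8) entrywise to $M^{2p-1}$ and $M$ therefore yields
$$\mathbb E\operatorname{Tr}M^{2p}\le2\rho^2(2p-1)\,\mathbb E\operatorname{Tr}M^{2p-2}.$$
Thus, $\mathbb E\operatorname{Tr}M^{2p}\le d(4p\rho^2)^p$ for every integer $p\ge1$.

Let $n_\rho$ count the eigenvalues of $H_\rho$ below $\alpha/2$. Since $M\preceq H_\rho-\alpha I$, we have $n_\rho\le(2/\alpha)^{2p}\operatorname{Tr}M^{2p}$. Hence,
$$\mathbb En_\rho\le4^{-p}d\qquad\text{for }\rho\le\rho_p:=\frac{\alpha}{8\sqrt p}.\tag{9}$$

*Step 3: Distance to a dilate.* Put $s_p:=2/(\alpha\rho_p)\le C\sqrt p$. Let $x-u(x)$ be the point of $s_pK$ nearest to $x$. Then $Du$ is symmetric with $0\preceq Du\preceq I$ almost everywhere, and
$$\langle u(x),x-u(x)\rangle\ge\langle u(x),s_pf(x)\rangle .$$
Using (8), $\mathbb Ef=0$ and $\operatorname{Tr}(Du\,H_\rho)\ge0$, we obtain
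$$\mathbb E|u|^2\le\mathbb E\operatorname{Tr}Du-s_p\int_0^{\rho_p}\mathbb E\operatorname{Tr}(Du\,H_\rho)\,d\rho=\frac1{\rho_p}\int_0^{\rho_p}\mathbb E\operatorname{Tr}\Big(Du\big(I-\tfrac2\alpha H_\rho\big)\Big)d\rho .$$
The last trace is at most $n_\rho$, so $\mathbb E|u|^2\le4^{-p}d$ by (9). With $r_p^2:=2\cdot4^{-p}d$, Markov's inequality gives
$$\gamma(D_p)\ge\tfrac12,\qquad D_p:=s_pK+r_pB^d.$$

*Step 4: Removing the Euclidean summand.* We use the usual proof of the dual Sudakov inequality. A body $D$ satisfies $\gamma(x+D)\ge e^{-|x|^2/2}\gamma(D)$. If $\gamma(D)\ge1/2$, a maximal packing therefore shows that $tB^d$ is covered by at most $2e^{t^2/2}$ translates of $2D$. Taking $t=4r_j$ and rescaling, $r_jB^d$ is covered by at most $2e^{8r_j^2}$ translates of $\frac12D_{j+1}$.

Apply this for $j=p,p+1,\dots$ as long as $r_j>1$. Then absorb the remaining ball using $B^d\subset\alpha^{-1/2}K$. It follows that $D_p$ is covered by at most $\exp(9\sum_{j\ge p}r_j^2)=e^{12r_p^2}$ translates of $tK$, where
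$$t=\alpha^{-1/2}+\sum_{j\ge p}2^{p-j}s_j\le C\sqrt p.$$
By Anderson's inequality, no translate has larger Gaussian measure than $tK$. So $\gamma(tK)\ge\frac12e^{-12r_p^2}$. The choice $p=\max\{1,\lceil\log_4(d/k)\rceil\}$ gives $r_p^2\le2k$ and completes the proof. ∎

## References

[BI] D. Brydges, J. Imbrie, Branched polymers and dimensional reduction, *Ann. of Math.* 158 (2003).

[BLL] H. Brascamp, E. Lieb, J. Luttinger, A general rearrangement inequality for multiple integrals, *J. Funct. Anal.* 17 (1974).

[BM] J. Bourgain, V. Milman, New volume ratio properties for convex symmetric bodies in $\mathbb R^n$, *Invent. Math.* 88 (1987).

[Bo] S. Bobkov, On Milman's ellipsoids and $M$-position of convex bodies, *Contemp. Math.* 545 (2011).

[BP] H. Busemann, C. Petty, Problems on convex bodies, *Math. Scand.* 4 (1956).

[BZ] J. Bourgain, G. Zhang, On a generalization of the Busemann–Petty problem, *MSRI Publ.* 34 (1999).

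[Ca] L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, *Comm. Math. Phys.* 214 (2000).

[CS] G. Chasapis, N. Skarmogiannis, Affine quermassintegrals of random polytopes, *J. Math. Anal. Appl.* 479 (2019).

[DP] N. Dafnis, G. Paouris, Estimates for the affine and dual affine quermassintegrals of convex bodies, *Illinois J. Math.* 56 (2012).

[DS] K. Davidson, S. Szarek, Local operator theory, random matrices and Banach spaces, *Handbook of the Geometry of Banach Spaces I* (2001).

[EG] M. Ehler, M. Gräf, Reproducing kernels for the irreducible components of polynomial spaces on unions of Grassmannians, arXiv (2014).

[EM] E. Milman, A comment on the low-dimensional Busemann–Petty problem, *Lecture Notes in Math.* 1910 (2007).

[GKS] R. Gardner, A. Koldobsky, T. Schlumprecht, An analytic solution to the Busemann–Petty problem on sections of convex bodies, *Ann. of Math.* 149 (1999).

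[Gr] E. Grinberg, Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies, *Math. Ann.* 291 (1991).

[He] T. Helmuth, Dimensional reduction for generalized continuum polymers, *J. Stat. Phys.* 165 (2016).

[HT] D. Huang, J. Tropp, Nonlinear matrix concentration via semigroup methods, *Electron. J. Probab.* 26 (2021).

[KKZ] A. Koldobsky, H. König, M. Zymonopoulou, The complex Busemann–Petty problem on sections of convex bodies, *Adv. Math.* 218 (2008).

[KL] B. Klartag, J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, *Geom. Funct. Anal.* 35 (2025).

[LZ] E. Lutwak, G. Zhang, Blaschke–Santaló inequalities, *J. Differential Geom.* 47 (1997).

[MP] K. Mészáros, A. Postnikov, Branched polymers and hyperplane arrangements, *Discrete Comput. Geom.* 50 (2013).

[MY] E. Milman, A. Yehudayoff, Sharp isoperimetric inequalities for affine quermassintegrals, *J. Amer. Math. Soc.* 36 (2023).

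[Ro] T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, *Far East J. Theor. Stat.* 48 (2014).

[RZ] B. Rubin, G. Zhang, Generalizations of the Busemann–Petty problem for sections of convex bodies, *J. Funct. Anal.* 213 (2004).

[Va] J. Vaaler, A geometric inequality with applications to linear forms, *Pacific J. Math.* 83 (1979).

[VM] V. Milman, Inégalité de Brunn–Minkowski inverse et applications à la théorie locale des espaces normés, *C. R. Acad. Sci. Paris* 302 (1986).

[Zh] G. Zhang, Sections of convex bodies, *Amer. J. Math.* 118 (1996).

[Zv] A. Zvavitch, The Busemann–Petty problem for arbitrary measures, *Math. Ann.* 331 (2005).
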